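\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
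\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The Ohsawa norm and Koll\'ar valuations]{Finiteness of the Ohsawa norm \\ and Koll\'ar valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demailly's $L^2$ extension theorem applies to sections with finite Ohsawa norm. Kim and Wang characterized this finiteness for a class of toric defining functions with isolated singularities. We characterize it for all quasi-plurisubharmonic defining functions. The Ohsawa norm is finite near a point exactly when a sublevel set of the tangent of the defining function, along any one log canonical place, has finite volume. This volume then computes the norm, and the place is unique.

We also show that a valuation centered at a point is the log canonical place of some defining function with finite Ohsawa norm if and only if it is a Koll\'ar valuation, that is, its graded ring is finitely generated and defines a klt singularity.
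\end{abstract}
\maketitle

\section{Introduction}

Let $\Psi$ be a quasi-plurisubharmonic (quasi-psh) function on a complex manifold $X$ of dimension $n$, and let $Y_0$ be the analytic set where $e^{-\Psi}$ is not locally integrable. The $L^2$ extension theorems of Ohsawa \cite{O01}, Demailly \cite{D15} and Zhou--Zhu \cite{ZZ22}, which go back to \cite{OT87}, extend a holomorphic section from $Y_0$ to $X$ provided that its Ohsawa norm is finite. We determine where this norm is finite, with no assumption on the singularities of $\Psi$.

\subsection{Singularities of the Ohsawa norm}

Fix a smooth volume form $dV$. The \textbf{Ohsawa norm} of a continuous function $g\ge0$ is
\[
\|g\|_\Psi=\sup_{K\ \mathrm{compact}}\ \limsup_{t\to-\infty}\int_{K\cap\{t<\Psi<t+1\}}g\,e^{-\Psi}\,dV .
\]
Following Kim and Wang \cite{KW25}, we call it \textbf{singular} at $y$ if $\|g\|_\Psi=\infty$ for every $g$ defined near $y$ with $g(y)>0$. It is \textbf{entirely singular} on a component $Y$ of $Y_0$ if it is singular at all points of $Y$. The extension theorem then applies only to sections that vanish on $Y$.

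Let $c_y(\Psi)$ be the log canonical threshold. The norm is singular at $y$ if $c_y(\Psi)<1$ and is not if $c_y(\Psi)>1$ \cite[Prop.~3.6]{KW25}. So we assume $c_y(\Psi)=1$. A \textbf{log canonical place} at $y$ is a quasimonomial valuation $v$ whose center contains $y$ and whose log discrepancy $A(v)$ equals $v(\Psi)$. We normalize it by $A(v)=1$.

For analytic singularities, Demailly \cite{D15} computed the Ohsawa norm on a log resolution, and Kim \cite{K21} showed that it is entirely singular on $Y$ exactly when $Y$ has more than one log canonical place. Demailly asked whether the norm behaves as well for non-analytic singularities (see \cite[Question~1.2]{KW25}). The following result gave a negative answer.

\begin{theorem}[{\cite[Theorem~1.5]{KW25}}]\label{KW}
Let $\Psi$ be a toric psh function on the unit polydisc with an isolated singularity at $0$, with $c_0(\Psi)=1$ and with Newton convex body $P$. Assume that $\Psi(z)-\sup_{\alpha\in P}\sum_j\alpha_j\log|z_j|^2$ is bounded. Then the Ohsawa norm is not singular at $0$ if and only if $\partial P$ is a hyperplane near $\one=(1,\dots,1)$.
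\end{theorem}

Kim and Wang expect finiteness to be exceptional for non-toric functions too, and they point out that their condition is specific to the toric case \cite[Remark~1.7]{KW25}. This leaves the following problem.

\begin{question}\label{Q}
For an arbitrary $\Psi$, when is the Ohsawa norm not singular at $y$? Which valuations can then be log canonical places?
\end{question}

\subsection{The tangent along a log canonical place}

A log canonical place $v$ at $y$ always exists (Lemma~\ref{exist}). It is monomial, with weights $\xi_1,\dots,\xi_r>0$, along a stratum $Z$ of a simple normal crossing divisor on a modification $\pi:X'\to X$. The modification does not resolve $\Psi$. However, we can rescale $\Psi$ along $Z$. Let $N$ be the normal bundle of $Z$ and $q:N\to X$ the natural map. In local coordinates with $Z=\{x=0\}$, put $\lambda_t(x,u)=(e^{t\xi_1/2}x_1,\dots,e^{t\xi_r/2}x_r,u)$. The limits
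\[
\Psi_v=\lim_{t\to-\infty}(\Psi\circ\pi\circ\lambda_t-t),\qquad
dV_v=\lim_{t\to-\infty}e^{-t}\lambda_t^*\pi^*dV
\]
exist and are globally defined on $N$. The \textbf{tangent} $\Psi_v$ is quasi-psh or identically $-\infty$. We define the \textbf{residue measure} on the center $\pi(Z)$ of $v$ by
\begin{equation}\label{mu}
\mu_v=q_*\bigl(1_{\{\Psi_v<0\}}\,dV_v\bigr).
\end{equation}

\subsection{Main results}

The first theorem answers the first half of Question~\ref{Q}.

\begin{theorem}\label{main}
Let $\Psi$ be quasi-psh with $c_y(\Psi)=1$, and let $v$ be any log canonical place at $y$. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item The Ohsawa norm of $\Psi$ is not singular at $y$.
\item The measure $\mu_v$ is finite on a neighborhood of $y$.
\item $\Psi_v\not\equiv-\infty$, and $e^{-\Psi_v}dV_v$ is locally integrable at every point of $N\setminus Z$ over $y$.
\end{enumerate}
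If they hold, then so do the following.
\begin{enumerate}[\rm(a)]
\item Near $y$, the set $Y_0$ is the center of $v$. For continuous $g$ supported near $y$,
\[
\lim_{t\to-\infty}\int_{\{t<\Psi<t+1\}}g\,e^{-\Psi}\,dV=\int g\,d\mu_v .
\]
\item $v$ is the only log canonical place at $y$.
\item For every nonzero $h\in\OO_{X,y}$ and all small $\ep>0$, the function
\begin{equation}\label{pert}
\Psi_{h,\ep}=(1-\ep v(h))\Psi+\ep\log|h|^2
\end{equation}
has threshold $1$ at $y$ and has $v$ as a log canonical place, and its Ohsawa norm is not singular at $y$.
\end{enumerate}
\end{theorem}

Part (a) extends Demailly's pushforward formula to functions that have no log resolution. Part (c) is the general form of the flatness of $\partial P$ in Theorem~\ref{KW}; see Remark~\ref{flat}.

For the second half of Question~\ref{Q}, recall that a quasimonomial valuation $v$ centered at $0\in\CC^n$ is a \textbf{Koll\'ar valuation} if the graded ring $\gr_v\OO_{\CC^n,0}$ is finitely generated and its spectrum is klt \cite{XZ25,LX24}. The divisorial ones are the Koll\'ar components.

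\begin{theorem}\label{kollar}
Let $v$ be a quasimonomial valuation centered at $0\in\CC^n$. The following are equivalent.
\begin{enumerate}[\rm(1)]
\item There is a psh germ $\Psi$ with $c_0(\Psi)=1$ that has $v$ as a log canonical place and whose Ohsawa norm is not singular at $0$.
\item $v$ is a Koll\'ar valuation.
\end{enumerate}
\end{theorem}

The cone over a nodal cubic in $\CC^3$ has log canonical places that are not Koll\'ar valuations \cite[\S6]{LXZ22}, \cite{LX24}. Hence \emph{every} defining function with such a place has singular Ohsawa norm at $0$. For centers of any dimension we obtain the following.

\begin{corollary}\label{slices}
Let $(X,\Psi)$ be log canonical, and let $Y$ be an irreducible component of $Y_0$.
\begin{enumerate}[\rm(1)]
\item If $Y$ has two distinct log canonical places, the Ohsawa norm is entirely singular on $Y$.
\item Suppose that the norm is not singular at a smooth point $y$ of $Y$, and take coordinates $(z',z'')$ at $y$ with $Y=\{z'=0\}$. Then the log canonical place at $y$ induces a Koll\'ar valuation on the slice $\{z''=b\}$ for almost every small $b$.
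\end{enumerate}
\end{corollary}

In the toric case, Theorem~\ref{main} removes both the isolatedness and the boundedness hypotheses from Theorem~\ref{KW}. Write $\Psi=g(\log|z_1|^2,\dots,\log|z_n|^2)$, let $g^*$ be the Legendre transform of $g$, and put $\Dom g^*=\{g^*<\infty\}$. The closure of $\Dom g^*$ is $P$.

\begin{corollary}\label{toric}
Let $\Psi$ be any toric psh function with $c_0(\Psi)=1$, and let $H$ be a supporting hyperplane of $P$ at $\one$. The Ohsawa norm is not singular at $0$ if and only if $\Dom g^*$ contains a neighborhood of $\one$ in $H$.
\end{corollary}

One might hope to replace the tangent in Theorem~\ref{main} by the valuative conditions on $\Psi$ found above, at least for functions that are maximal for their valuations, as those in Theorem~\ref{KW} are. Example~\ref{example} shows that this fails already in $\CC^2$.

The main tool is a sharp $L^2$ extension theorem from a valuation, Proposition~\ref{key}. We prove it by the method of Berndtsson and Lempert \cite{BL16}, with their weights and their duality argument; see \cite{HTW23} for another generalization of that method. Its sharp constant forces the volume of $\{\Psi<t\}$ to concentrate in thin tubes around $v$. Such tubes were used for lower volume bounds by Jonsson and Musta\c{t}\u{a} \cite{JM14}. We also use an inequality of Guan \cite{Gu19} and strong openness \cite{GZ15a}. Finite generation comes from the theorem of Xu and Zhuang \cite{XZ25}, and the idea of testing it by small multiples of divisors is due to Liu, Xu and Zhuang \cite{LXZ22}.

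Section 2 treats valuations and tangents. Section 3 proves the extension theorem, and Section 4 the results above.

\section{Quasimonomial valuations and plurisubharmonic functions}

All statements are local. We take $X$ open in $\CC^n$ and let $dV$ be Lebesgue measure. We write $s_+=\max(s,0)$, and $\JJ$ for multiplier ideals.

\subsection{Places}

A \textbf{place} at $y$ consists of the following data:
\begin{itemize}
\item a projective modification $\pi:X'\to U_0$ of a ball $U_0\ni y$, with $X'$ smooth, and a simple normal crossing divisor $E$ containing the exceptional locus;
\item components $E_1,\dots,E_r$ of $E$, and a connected component $Z$ of their intersection such that $Z\cap\pi^{-1}(y)$ is nonempty and connected;
\item weights $\xi_1,\dots,\xi_r>0$.
\end{itemize}
We shrink $U_0$ freely, replacing $Z$ by its component containing $Z\cap\pi^{-1}(y)$. The \textbf{center} is $W=\pi(Z)$. As in \cite{XZ25}, all models are projective. After shrinking, a quasimonomial valuation whose center contains $y$ gives a place at $y$.

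Near a point of $Z$ choose coordinates $(x,u)\in\CC^r\times\CC^{n-r}$ with $E_j=\{x_j=0\}$, and put
\[
\Phi=\max_j\ \xi_j^{-1}\log|x_j|^2 .
\]
For quasi-psh $\vp$, the Kiselman number $v(\vp)$ is the largest $\sigma$ with $\vp\circ\pi\le\sigma\Phi+O(1)$ locally. It is independent of the coordinates and of the point of $Z$ \cite{Ks94}, \cite[Lemma~3.1]{JM14}. The function $v(h)=v(\log|h|^2)$ is a valuation on $\OO_{X,y}$, and we identify places that give the same valuation.

The Jacobian of $\pi$ is $x^{a-\one}J_0(x,u)$, where $a_j\ge1$ is the log discrepancy of $E_j$ and $J_0(0,u)\not\equiv0$. Unless stated otherwise we normalize $A(v)=\sum a_j\xi_j=1$.

We use two standard facts. By orthogonality of monomials in $x$,
\begin{equation}\label{val1}
|f|^2e^{-\vp}\text{ integrable near a point of }W\ \Longrightarrow\ v(f)+1>v(\vp).
\end{equation}
In particular $c_y(\vp)\ge1$ implies $v(\vp)\le1$. By Demailly approximation \cite{D92},
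\begin{equation}\label{val2}
v(\JJ(m\vp))\le m\,v(\vp).
\end{equation}
Together they show that $v(\vp)$ is determined by the valuation on $\OO_{X,y}$.

\begin{lemma}\label{exist}
If $c_y(\Psi)=1$, there is a log canonical place at $y$.
\end{lemma}

\begin{proof}
Let $B\ni y$ be a ball on which $\Psi$ is log canonical, and let $Y\ni y$ be a component of $Y_0\cap B$. By Kim and Koll\'ar \cite{KK23}, there is a log canonical place $w$ near a general point of $Y$ whose center is open in $Y$. Let $\mfa_m$ be the ideal sheaf generated by the $f\in\OO(B)$ with $w(f)\ge m$. Its threshold is at most $1/m$ on the center of $w$, hence on $Y$, hence at $y$.

On an excellent regular $\QQ$-scheme, a finite threshold of a graded sequence of ideals is computed by a quasimonomial valuation. This is Xu's theorem \cite{X20} combined with the reduction to affine space in \cite[\S7]{JM12}. Applied to $\OO_{X,y}$, it gives a place $v$ at $y$ with $v(\mfa_m)\ge m$ for all $m$. By \eqref{val1}, $\JJ(m\Psi)\subset\mfa_{m-1}$. So \eqref{val2} gives $mv(\Psi)\ge m-1$, and $v(\Psi)=1$.
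\end{proof}

\subsection{Tangents}

The coordinates $(x,u)$ also give local coordinates on $N=\bigoplus_j\OO(E_j)|_Z$. For $\tau\in\CC$, let $\lambda_\tau$ multiply $x_j$ by $e^{\tau\xi_j/2}$. Let $T$ be the compact torus that is the closure of $\{\lambda_\tau:\tau\in i\RR\}$.

\begin{lemma}\label{tangent}
Let $\vp$ be psh, $\sigma=v(\vp)$ and $\vp_t=\vp\circ\pi\circ\lambda_t-\sigma t$. The pointwise limit
\begin{equation}\label{pointwise}
\vp_v(x,u)=\lim_{t\to-\infty}\ \max_{\theta\in T}\vp_t(\theta x,u)
\end{equation}
exists. Either $\vp_v\equiv-\infty$ and $\vp_t\to-\infty$ locally uniformly, or $\vp_v$ is psh and $\vp_t\to\vp_v$ in $L^1_{\rm loc}$. The function $\vp_v$ is well defined on $N$ and satisfies $\vp_v\circ\lambda_\tau=\vp_v+\sigma\re\tau$.
\end{lemma}

\begin{proof}
We have $\vp_t\le\sigma\Phi+C$. Let $\vp_t^*$ be the maximum in \eqref{pointwise}. The function $\tau\mapsto\vp^*_{\re\tau}(x,u)$ is subharmonic and bounded above on a left half-plane. So $\vp_t^*$ is convex and nondecreasing in $t$, and it decreases to a limit $\vp_v$ that is psh or $\equiv-\infty$. In the second case $\vp_t\le\vp_t^*\to-\infty$ locally uniformly.

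In the first case, no subsequence of $\vp_t$ tends to $-\infty$ locally uniformly. Let $\psi$ be the $L^1_{\rm loc}$ limit of a subsequence. Since $\psi\le\sigma\Phi+C$, the subharmonic function $\tau\mapsto\psi(\lambda_\tau(x,u))-\sigma\re\tau$ is bounded above on $\CC$, hence constant. By upper semicontinuity $\psi$ is $T$-invariant. Hartogs' lemma, applied on $T$-orbits, gives $\vp_v\le\psi$. The inequality $\vp_t\le\vp_t^*$ gives $\psi\le\vp_v$. Hence $\vp_t\to\vp_v$.

Finally, a change of adapted coordinates, conjugated by $\lambda_t$, converges locally uniformly to the corresponding transition map of $N$. So the limits glue.
\end{proof}

For smooth $\chi$, the tangent of $\vp+\chi$ is $\vp_v+\chi\circ q$; this covers quasi-psh functions. For holomorphic $h\ne0$, the tangent of $\log|h|^2$ is $\log|h_v|^2$, where the initial form $h_v$ is a nonzero holomorphic function on $N$. The form $dV_v$ has density $|x^{a-\one}J_0(0,u)|^2$, and $\lambda_t^*dV_v=e^tdV_v$.

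\subsection{The residue measure}

In this subsection $v(\Psi)=1$, but $\Psi$ is not assumed log canonical. Define $\mu_v$ by \eqref{mu}. By homogeneity, the level sets $\{\Psi_v=s\}$, $s\in\RR$, are null, and the part of $\{\Psi_v<s\}$ over a Borel set $B$ has volume $e^s\mu_v(B)$. So if $\Psi_v\not\equiv-\infty$ and $\mu_v(B)<\infty$, then
\begin{equation}\label{layer}
\int_{q^{-1}(B)}\chi(\Psi_v)\,dV_v=\mu_v(B)\int_\RR\chi(s)e^s\,ds\qquad(\chi\ge0).
\end{equation}

\begin{lemma}\label{open}
Conditions {\rm(2)} and {\rm(3)} of Theorem~\ref{main} are equivalent. If they hold for $\Psi$, they hold for $\Psi_{h,\ep}$ for each nonzero $h\in\OO_{X,y}$ and all small $\ep>0$.
\end{lemma}

\begin{proof}
Choose hermitian metrics on the summands of $N$, and put $\Phi_N=\max_j\xi_j^{-1}\log\|x_j\|^2$ and $S=\{0\le\Phi_N\le1\}$. Write $dV_v=e^s\,ds\,d\varsigma$, where $s=\Phi_N$ and $d\varsigma$ is a measure on $\{\Phi_N=0\}$. The function $\Psi_v-\Phi_N$ is constant on the orbits of $\lambda_t$, so integration in $s$ gives
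\[
\mu_v(B)=\int_{S\cap q^{-1}(B)}e^{-\Psi_v}\,dV_v .
\]
The map $q$ is proper on $S$, and every orbit in $N\setminus Z$ meets the interior of $S$. This proves the equivalence.

Assume (3). Locally $dV_v$ has the squared modulus of a holomorphic function as its density. So strong openness \cite{GZ15a} gives $\eta>0$ such that $e^{-(1+\eta)\Psi_v}dV_v$ is integrable near the compact set $S\cap q^{-1}(y)$. We have $v(\Psi_{h,\ep})=1$, and the tangent of $\Psi_{h,\ep}$ is $(1-\ep v(h))\Psi_v+\ep\log|h_v|^2$. A small negative power of $|h_v|$ is integrable near $S\cap q^{-1}(y)$, and $\Psi_v$ is bounded above there. H\"older's inequality gives (3) for $\Psi_{h,\ep}$.
\end{proof}

It is convenient to have one chart along a dense part of $Z$. Embed $X'$ in $U_0\times\mathbb P^k$ and remove a hyperplane that misses a point $z_0\in Z$. The result is Stein. On it choose holomorphic functions $x_j$ vanishing on $E_j$ with $dx_j(z_0)\neq0$. Choose also $x_0$ vanishing on $(\bigcap E_j)\setminus Z$ with $x_0(z_0)\ne0$. Remove the hypersurfaces $\Div(x_j)-E_j$ and $\{x_0=0\}$. We obtain a Stein manifold $M_0$ on which $\Div(x_j)=E_j$, and $Z^\circ=\{x_1=\dots=x_r=0\}=Z\cap M_0$ has full measure in $Z$.

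By the Docquier--Grauert theorem there is a holomorphic retraction $u$ onto $Z^\circ$ from a neighborhood. Then $(x,u)$ identifies a neighborhood of $Z^\circ$ in $M_0$ with a neighborhood of the zero section in $N|_{Z^\circ}=\CC^r\times Z^\circ$. The function $\Phi$ is now psh on all of $M_0$.

For compact $K\subset\CC^r\times Z^\circ$ and $t\ll0$, define the \textbf{tube} $K_t=\pi(\lambda_tK)$. Then
\begin{equation}\label{thin}
\dist(\cdot,W)\le C_K\,e^{t\min_j\xi_j/2}\quad\text{on }K_t .
\end{equation}
Let $g$ be continuous, and let $\chi$ be bounded on $[-\infty,\infty)$ and continuous except at finitely many real points. A change of variables and Lemma~\ref{tangent} give
\begin{equation}\label{tube}
\lim_{t\to-\infty}e^{-t}\int_{K_t}g\,\chi(\Psi-t)\,dV=\int_K(g\circ q)\,\chi(\Psi_v)\,dV_v .
\end{equation}

\subsection{Koll\'ar valuations}

Let $(R,\mfm)$ be the algebraic local ring of $\CC^n$ at $0$. It has the same completion as $\OO_{\CC^n,0}$. So the two rings have the same quasimonomial valuations centered at $0$, with the same log discrepancies and graded rings \cite[\S3, \S5]{JM12}. Put $\mfa_m(v)=\{f\in R: v(f)\ge m\}$ and $w(\mfa_\bullet(v))=\lim_m w(\mfa_m(v))/m$. We use the following known criteria.

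\begin{theorem}[\cite{XZ25,C24}]\label{XZ}
Let $v$ be quasimonomial and centered at $0$, with $A(v)=1$.
\begin{enumerate}[\rm(i)]
\item Suppose that for each nonzero $h\in\mfm$ and all small $\ep>0$,
\begin{equation}\label{ineq}
A(w)\ge\ep\,w(h)+(1-\ep v(h))\,w(\mfa_\bullet(v))
\end{equation}
for all divisorial $w$ centered at $0$. Then $v$ is a Koll\'ar valuation.
\item Suppose that $v$ is a Koll\'ar valuation. Then for each nonzero $h\in\mfm$ there are $\ep>0$ and a $\QQ$-divisor $\Gamma\ge\ep\Div(h)$ that is log canonical near $0$ and has $v(\Gamma)=1$.
\end{enumerate}
\end{theorem}

We indicate how to read (i) off from \cite{XZ25}. For small rational $\ep$, inequality \eqref{ineq} says that $v$ computes the threshold of $\mfa_\bullet(v)$ on the klt pair $(\CC^n,\ep\Div h)$. A quasimonomial valuation with this property is a log canonical place of a $\QQ$-complement of the pair \cite[Lemma~3.2]{XZ25}. Take a log smooth model for $v$ with an ample exceptional divisor, and let $\Div h$ be the image of a general member of a large multiple of it. The resulting complement is special in the sense of \cite[Definition~3.1]{XZ25}, so $v$ is a Koll\'ar valuation by \cite[Theorem~4.1]{XZ25}. Part (ii) is contained in \cite[Lemma~3.8]{C24}. See also the survey \cite[\S4]{Zh23}.

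\section{$L^2$ extension from a place}

\subsection{Two known estimates}

\begin{theorem}[\cite{B09,GZ15b}]\label{bern}
Let $M$ be a Stein manifold and let $\phi(\tau,z)$ be psh on $\CC\times M$, and bounded when $\tau$ is bounded. On the space of $L^2$ holomorphic $n$-forms put $\|\alpha\|_\tau^2=\int_M|\alpha|^2e^{-\phi(\tau,\cdot)}$. For every bounded linear functional $\ell\neq0$, the function $\log\|\ell\|_\tau^2$ is subharmonic in $\tau$.
\end{theorem}

This is Berndtsson's theorem. On a Stein manifold it follows from the optimal $L^2$ extension theorem, as Guan and Zhou observed. One extends an extremal unit vector at the center of a disc to a holomorphic family $\alpha_\tau$ for which the mean of $\|\alpha_\tau\|^2_\tau$ is at most $1$. Then one applies the submean inequality to $\log|\ell(\alpha_\tau)|^2$.

\begin{theorem}[{\cite[Prop.~2.1, Lemma~2.1]{Gu19}}]\label{guan}
Let $\vp<0$ be psh on a ball $B$ with center $o$, and suppose that $e^{-\vp}$ is not integrable near $o$. Then for $F\in\OO(B)$ and $t\le0$,
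\[
\int_{\{\vp<t\}}|F|^2\,dV\ \ge\ e^t\,\Vol(B)\,|F(o)|^2 .
\]
\end{theorem}

\subsection{The extension theorem}

\begin{proposition}\label{key}
Let $v$ be a place at $y$ and let $\Psi$ be psh on $U_0$ with $v(\Psi)=1$. Let $U\Subset U_0$ be a ball centered at $y$ with $I:=\mu_v(U)<\infty$. For all $p>1$ and $t\in\RR$ there is $F\in\OO(U)$ with $F=1$ on $W\cap U$ and
\[
\int_U|F|^2e^{-p(\Psi-t)_+}\,dV\ \le\ \frac{p}{p-1}\,I\,e^t .
\]
\end{proposition}

\begin{proof}
Put $M=M_0\cap\pi^{-1}(U)$, which is Stein, and $\omega=\pi^*(dz_1\wedge\dots\wedge dz_n)$. We normalize so that $|\omega|^2=\pi^*dV$. Near $Z\cap M$ a holomorphic $n$-form expands as $\alpha=\sum_bx^b\,dx\wedge\alpha_b(u)$. Write $\alpha_*$ for the coefficient with $b=a-\one$. The form $\omega_*$ is nonzero on a dense set, and $(f\omega)_*=f|_Z\,\omega_*$ for holomorphic $f$.

Exhaust $M$ by Stein open sets $M_k\Subset M$. Fix $k$, and on the $L^2$ holomorphic $n$-forms on $M_k$ put
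\[
G_k=\max(\Psi\circ\pi,\ \Phi-k),\qquad
\|\alpha\|_s^2=\int_{M_k}|\alpha|^2e^{-p(G_k-s)_+}.
\]
The truncation by $\Phi-k$ hides all singularities of $\Psi$ except those near $v$.

\emph{Step 1. We show that}
\begin{equation}\label{step1}
\limsup_{s\to-\infty}e^{-s}\|\omega\|_s^2\le\frac p{p-1}\,I .
\end{equation}
On $M_k\cap\{|x|\ge\delta\}$ the function $G_k$ is bounded below. This part contributes $O(e^{(p-1)s})$, which tends to $0$. For small $\delta$, the rest of $M_k$ lies in the chart $(x,u)$, over a compact subset of $Z\cap M$. There we substitute $\lambda_s$. The new integrand is at most $C|x^{a-\one}|^2e^{-p(\Phi-k)_+}$. This bound is integrable over $\CC^r$, because $p>1$ and $\int_{\{\Phi<\sigma\}}|x^{a-\one}|^2$ is a constant times $e^\sigma$. By Lemma~\ref{tangent} and dominated convergence, the upper limit is at most $\int_{q^{-1}(U)}e^{-p(\Psi_v)_+}dV_v$. By \eqref{layer} this equals $Ip/(p-1)$.

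\emph{Step 2.} For a smooth $(n-r,0)$-form $\beta$ with compact support in $Z\cap M_k$, put
\[
\ell_\beta(\alpha)=\int_Z\alpha_*\wedge\bar\beta .
\]
Near $\supp\beta$ we have $G_k\le\Phi+C$. So for $s\ll0$ the weight equals $1$ on $\{\Phi<s-C\}\times\supp\beta$. Monomials in $x$ are orthogonal on this family of polydiscs, and therefore
\[
\|\alpha\|_s^2\ \ge\ c\,e^s\int_{\supp\beta}|\alpha_*|^2\ \ge\ c'e^s|\ell_\beta(\alpha)|^2 .
\]
Thus $s+\log\|\ell_\beta\|_s^2$ is bounded above as $s\to-\infty$. It is convex by Theorem~\ref{bern}, applied to $p(G_k-\re\tau)_+$. Hence it is nondecreasing. With \eqref{step1} this gives
\[
e^t\|\ell_\beta\|_t^2\ \ge\ \limsup_{s\to-\infty}\frac{|\ell_\beta(\omega)|^2}{e^{-s}\|\omega\|_s^2}\ \ge\ \frac{p-1}{p\,I}\,|\ell_\beta(\omega)|^2 .
\]
The $\ell_\beta$ form a linear space. By the Hahn--Banach theorem there is a form $\alpha^{(k)}$ on $M_k$ with $\ell_\beta(\alpha^{(k)})=\ell_\beta(\omega)$ for all $\beta$ and with $\|\alpha^{(k)}\|_t^2\le Ie^tp/(p-1)$. The first condition says that $\alpha^{(k)}_*=\omega_*$ on $Z\cap M_k$.

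\emph{Step 3.} As $k\to\infty$, the weights increase to $e^{-p(\Psi\circ\pi-t)_+}$. A subsequence of $\alpha^{(k)}$ therefore converges locally uniformly on $M$ to a form $\alpha$ with $\alpha_*=\omega_*$. By Fatou's lemma, $\alpha$ satisfies the same bound for the limit weight. This weight is bounded below, so $\alpha$ is $L^2$ and extends across the removed hypersurfaces. It descends to $U$, that is, $\alpha=(F\circ\pi)\,\omega$ with $F\in\OO(U)$. Finally $\alpha_*=\omega_*$ means that $F=1$ on $W\cap U$.
\end{proof}

The next statement is a form of inversion of adjunction for a place.

\begin{corollary}\label{inversion}
If $\Psi$ is quasi-psh, $v(\Psi)=1$ and $\mu_v$ is finite near $y$, then $c_y(\Psi)=1$.
\end{corollary}

\begin{proof}
Adding a smooth function changes neither the hypotheses nor the conclusion. So let $\Psi$ be psh and negative. By \eqref{val1}, $c_y(\Psi)\le1$. Suppose that $e^{-c\Psi}$ is not integrable near $y$ for some $c<1$. Apply Theorem~\ref{guan} to $c\Psi$ and to the function $F$ of Proposition~\ref{key}, which has $F(y)=1$. We get $e^{ct}\le Ce^t$ for all $t<0$, which is absurd.
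\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem~\ref{main}}

The equivalence of (2) and (3) is in Lemma~\ref{open}.

\medskip
\noindent\emph{{\rm(1)} implies {\rm(2)}.}
There is a ball $U\ni y$ with $\Vol(U\cap\{t<\Psi<t+1\})\le Ce^t$ for $t\ll0$. Summing over overlapping intervals gives $\Vol(U\cap\{\Psi<t\})\le C'e^t$. By \eqref{tube}, the set $K\cap\{\Psi_v<0\}$ has volume at most $C'$ for every compact $K\subset\CC^r\times Z^\circ$ over $U$. Hence $\mu_v(U)\le C'$.

\medskip
\noindent\emph{{\rm(2)} implies {\rm(a)} and {\rm(1)}.}
First let $\Psi$ be psh and negative, and choose $U$ as in Proposition~\ref{key}. Fix $p$ with $1<p<1+\min_j\xi_j$, and let $F_t$ be the resulting functions, for $t<0$. Put
\[
d\nu_t=e^{-t}e^{-p(\Psi-t)_+}dV,\qquad
\epsilon(K)=\int_{q^{-1}(U)\setminus K}e^{-p(\Psi_v)_+}dV_v ,
\]
where $K\subset\CC^r\times Z^\circ$ is compact and lies over $U$. By \eqref{layer}, $\epsilon(K)\to0$ as $K$ increases.

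\emph{Step 1. The mass of $F_t$ lies in the tubes.}
Since $e^{-p(\Psi-t)_+}\ge e^{pt}$, we have $\int_U|F_t|^2dV\le Ce^{(1-p)t}$. Cauchy's estimates give, on each compact subset of $U$,
\begin{equation}\label{lip}
|F_t-1|\le C\,e^{(1-p)t/2}\dist(\cdot,W).
\end{equation}
By \eqref{thin} and the choice of $p$, it follows that $\sup_{K_t}|F_t-1|\to0$. So \eqref{tube} and \eqref{layer} give
\[
\int_{K_t}|F_t|^2d\nu_t\ \longrightarrow\ \frac p{p-1}I-\epsilon(K).
\]
Subtracting this from the estimate of Proposition~\ref{key}, we obtain
\begin{equation}\label{escape}
\limsup_{t\to-\infty}\int_{U\setminus K_t}|F_t|^2\,d\nu_t\le\epsilon(K).
\end{equation}

\emph{Step 2. $Y_0=W$ near $y$.}
We have $W\subset Y_0$ by \eqref{val1}. Let $Q\subset(Y_0\cap U)\setminus W$ be compact. The balls of a small fixed radius centered at points of $Q$ lie in $U$ and miss $K_t$ for $t\ll0$. Theorem~\ref{guan} on these balls and \eqref{escape} give $\limsup_t\sup_Q|F_t|^2\le C_Q\,\epsilon(K)$ for every $K$. Thus $F_t\to0$ uniformly on $Q$.

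If the germ of $Y_0$ at $y$ were not contained in $W$, there would be an analytic disc in $Y_0\cap U$ centered at $y$ whose boundary misses $W$. The maximum principle would give $F_t(y)\to0$. This contradicts $F_t(y)=1$.

\emph{Step 3. The volume of the sublevel sets lies in the tubes.}
By strong openness, $\JJ((1+\eta)\Psi)=\JJ(\Psi)$ near $y$ for some $\eta>0$. By Step 2 this ideal has zero set $W$. \L ojasiewicz's inequality gives a ball $U'\Subset U$ around $y$ and $m>0$ with
\[
\int_{U'}\dist(\cdot,W)^m\,e^{-(1+\eta)\Psi}\,dV<\infty .
\]
Choose $\delta>0$ with $m\delta<\eta$. Now take $p$ so close to $1$ that also $p-1<2\delta$.

Fix $L>0$. The part of $U'\cap\{\Psi<t+L\}$ where $\dist(\cdot,W)>e^{\delta t}$ has volume $O(e^{(1+\eta-m\delta)t})=o(e^t)$. On the remaining part, $F_t\to1$ uniformly by \eqref{lip}, and $d\nu_t\ge e^{-pL}e^{-t}dV$. So \eqref{escape} gives
\begin{equation}\label{tight}
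\limsup_{t\to-\infty}\ e^{-t}\Vol\bigl((U'\cap\{\Psi<t+L\})\setminus K_t\bigr)\le e^{pL}\epsilon(K).
\end{equation}

\emph{Step 4.}
For each $L$, the left side of \eqref{tight} tends to $0$ as $K$ increases. This property and Step 2 are unaffected by adding a smooth function to $\Psi$. So both hold for quasi-psh $\Psi$.

Let $g$ be continuous with compact support in $U'$. Apply \eqref{tube} with $\chi(s)=e^{-s}1_{(0,1)}(s)$, bound the integral outside $K_t$ by \eqref{tight}, and let $K$ increase. By \eqref{layer},
\[
\lim_{t\to-\infty}\int_{\{t<\Psi<t+1\}}g\,e^{-\Psi}dV
=\int_N(g\circ q)\,\chi(\Psi_v)\,dV_v=\int g\,d\mu_v<\infty .
\]
This proves (a) and (1).

\medskip
\noindent\emph{Proof of {\rm(c)}.}
By Lemma~\ref{open}, the residue measure of $\Psi_{h,\ep}$ is finite near $y$. By Corollary~\ref{inversion}, $c_y(\Psi_{h,\ep})=1$, so $v$ is a log canonical place of $\Psi_{h,\ep}$. Now apply the implication from (2) to (1) to this function.

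\medskip
\noindent\emph{Proof of {\rm(b)}.}
Let $w$ be another log canonical place at $y$. By (c) and \eqref{val1},
\[
1\ge w(\Psi_{h,\ep})=1+\ep\,(w(h)-v(h)).
\]
So $w(h)\le v(h)$ for all $h$. Condition (1) does not refer to $v$, so (c) holds for $w$ as well. This gives the opposite inequality, and $w=v$. \qed

\subsection{Proof of Theorem~\ref{kollar}}

\emph{{\rm(1)} implies {\rm(2)}.}
By \eqref{val1}, $\JJ(m\Psi)\subset\mfa_{m-1}(v)\OO_{\CC^n,0}$. With \eqref{val2} this gives $w(\Psi)\ge w(\mfa_\bullet(v))$ for every divisorial $w$ centered at $0$. By Theorem~\ref{main}(c), $A(w)\ge w(\Psi_{h,\ep})$ for all small $\ep$, where the range of $\ep$ depends only on $h$ and $\Psi$. Hence \eqref{ineq} holds, and Theorem~\ref{XZ}(i) applies.

\medskip
\noindent\emph{{\rm(2)} implies {\rm(1)}.}
Choose $f_1,\dots,f_k\in\mfm$, including the coordinates, whose initial forms generate $\gr_vR$. Put
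\[
\Psi=\log\sum_i|f_i|^{2/v(f_i)} .
\]
Then $v(\Psi)=1$. It suffices to prove that $\Vol\{\Psi<t\}=O(e^t)$ near $0$, since this gives both $c_0(\Psi)\ge1$ and the finiteness of the Ohsawa norm.

Let $w$ be quasimonomial and centered at $0$, not necessarily normalized. Put $c=w(\Psi)=\min_iw(f_i)/v(f_i)$. We claim that $A(w)\ge c$, with equality only if $w=cv$.

The values of $v$ on $R$ form a discrete set. By Izumi's inequality, $\mfa_m(v)$ lies in any given power of $\mfm$ for large $m$. Subtract initial forms successively from a given $h\in R$. This shows that, modulo any power of $\mfm$, $h$ is a linear combination of monomials in the $f_i$ of $v$-value at least $v(h)$. Thus $w\ge cv$ on $R$. With $\Gamma$ as in Theorem~\ref{XZ}(ii),
\[
A(w)\ge w(\Gamma)\ge\ep w(h)+c\,v(\Gamma-\ep\Div h)=c+\ep\,(w(h)-cv(h)).
\]
Since $h$ is arbitrary, the claim follows.

Take a log resolution $\pi$ of the ideal $f_1\cdots f_k\,\mfm$. Near a point of $\pi^{-1}(0)$ choose algebraic local coordinates $x$ in which the $f_i$ and the Jacobian are monomials up to units. Put $s_j=-\log|x_j|^2$, and let $w_s$ be the monomial valuation with weights $s\in\RR^n_{\ge0}$. Then $A(w_s)=a\cdot s$ with all $a_j\geq1$. The function $L(s)=w_s(\Psi)$ is concave, homogeneous and piecewise linear, and $\Psi\circ\pi=-L(s)+O(1)$. Up to a bounded factor, $\pi^*dV$ is $e^{-a\cdot s}ds$ times the angular measure.

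If $L(s)>0$, then $w_s$ is centered at $0$. So by the claim, $a\cdot s-L(s)$ is nonnegative and vanishes on at most one ray. By piecewise linearity there are $s_0\in\RR^n_{\ge0}$ with $L(s_0)>0$ and $\kappa>0$ such that
\[
a\cdot s-L(s)\ge\kappa\dist(s,\RR s_0).
\]
Also $L(s+\tau s_0)\ge L(s)+\tau L(s_0)$ for $\tau\ge0$. Integrating first along the lines parallel to $s_0$, we get
\[
\int_{\{L>-t-C\}}e^{-a\cdot s}\,ds\ \le\ C'e^t\int_{\RR^n/\RR s_0}e^{-\kappa|s'|}\,ds'=O(e^t).
\]
Finitely many such charts cover $\pi^{-1}(0)$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{slices}]
Part (1) follows from Theorem~\ref{main}(b) at each point of $Y$.

For (2), adding a smooth function, we may assume that $\Psi$ is psh. By Theorem~\ref{main}, the place $v$ at $y$ has center $Y$ near $y$, and $\mu_v$ is finite near $y$. Put $S_b=\{z''=b\}$. By Sard's theorem, almost every $b$ is a regular value of $z''\circ\pi$ on $X'$ and on all strata of $E$. For almost every $b$, then, $\pi^{-1}(S_b)\to S_b$ is a smooth modification on which $E$ has simple normal crossings. Each component of $Z\cap\pi^{-1}(S_b)$, with the weights $\xi$, gives a place $v_b$ on $S_b$ centered at $(0,b)$.

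Take $z''\circ\pi$ as part of the coordinates $u$. The Jacobian of the slice is the restriction of that of $\pi$. So $A(v_b)=1$, and $dV_v$ is the product of $dV_{v_b}$ with Lebesgue measure in $b$. By Fubini's theorem, the slice of $\{\Psi_v<0\}$ has finite volume for almost every $b$. For such $b$, the bound $\Psi\circ\pi\le\Phi+O(1)$ and formula \eqref{pointwise} show that $v_b(\Psi|_{S_b})=1$ and that the tangent of $\Psi|_{S_b}$ is the restriction of $\Psi_v$. Now apply Corollary~\ref{inversion}, Theorem~\ref{main} and Theorem~\ref{kollar} to $\Psi|_{S_b}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{toric}]
Write $H=\{\alpha\cdot\xi=1\}$ with $\xi\in\RR^n_{\ge0}$ and $\sum\xi_j=1$. The monomial valuation $v$ with weights $\xi$ is a log canonical place \cite[Prop.~2.8]{KW25}. We take $\pi$ to be the identity and $Z=\{z_j=0\text{ whenever }\xi_j>0\}$.

Since $g$ is increasing, shrinking the polydisc does not change $\Dom g^*$. Extend $g$ by $+\infty$ outside its domain. The tangent of $\Psi$ corresponds to the convex function
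\[
g_\xi(s)=\inf_{t}\,\bigl(g(s+t\xi)-t\bigr).
\]
Its Legendre transform is $\sup_t\,(g^*(\alpha)-t(\alpha\cdot\xi-1))$. This equals $g^*$ on $H$ and $+\infty$ off $H$. The $\mu_v$-measure of the polydisc is a positive constant times
\[
\int_{\RR^n/\RR\xi}e^{\one\cdot s-g_\xi(s)}\,ds .
\]
For a convex function $f$ whose domain has nonempty interior, $e^{-f}$ is integrable if and only if $0$ is interior to $\{f^*<\infty\}$. So the integral is finite exactly when $\one$ is interior to $H\cap\Dom g^*$ in $H$. Apply Theorem~\ref{main}.
\end{proof}

\begin{remark}\label{flat}
Under the hypotheses of Theorem~\ref{KW} we have $\Dom g^*=P$. Since $P+\RR^n_{\ge0}=P$, Corollary~\ref{toric} then reduces to that theorem.

For toric $\Psi$ and $h=z_j$, the function \eqref{pert} is log canonical exactly when $(\one-\ep e_j)/(1-\ep\xi_j)\in P$, where $e_j$ is the $j$th basis vector. These $n$ points span a simplex in $H$ with $\one$ in its interior. So in the toric case, the log canonicity in Theorem~\ref{main}(c) is precisely the condition that $\partial P$ be a hyperplane near $\one$.
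\end{remark}

\begin{example}\label{example}
We construct a psh function $\Psi$ near $0\in\CC^2$, with $c_0(\Psi)=1$, that has the following properties.
\begin{itemize}
\item Its only log canonical place at $0$ is the Koll\'ar valuation $v=\frac12\ord_0$.
\item For every $h\neq0$, the function $\Psi_{h,\ep}$ is log canonical at $0$ for small $\ep$.
\item Every psh germ $\vp$ with $w(\vp)\ge w(\Psi)$ for all divisorial $w$ satisfies $\vp\le\Psi+O(1)$.
\item Its Ohsawa norm is singular at $0$.
\end{itemize}
Put
\[
\Psi=\tfrac32\log|z|^2+\sum_{j\ge1}2^{-j-1}\log|f_j|^2,\qquad f_j=e^{-2^j}z_1-z_2^2 .
\]
Write $D(w)=A(w)-2w(\mfm)\ge0$. Since $(f_j,z_2)$ are coordinates, $w(\mfm)\le w(f_j)\le w(\mfm)+D(w)$. Hence
\[
2w(\mfm)\le w(\Psi)\le A(w)-\tfrac12D(w).
\]
By the valuative criterion \cite{BFJ08}, $\Psi$ is log canonical, and $v(\Psi)=1$.

The function $2\log|z|^2$ has finite Ohsawa norm. Theorem~\ref{main}, applied to it, shows that $D(w)=0$ only for multiples of $v$. It also gives $\ep\,(w(h)-2v(h)w(\mfm))\le D(w)$ for all $w$, when $\ep$ is small. The first two properties follow.

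If $\vp$ is as in the third property, Siu's decomposition shows that $\vp-\sum2^{-j-1}\log|f_j|^2$ is psh. Its Lelong number at $0$ is at least that of $\frac32\log|z|^2$, so $\vp\le\Psi+O(1)$.

Finally, the initial form of $f_j$ is $e^{-2^j}z_1$. Bounding $|f_j|$ by $2|z|$ for $j>k$, we get $\Psi_v\le2\log|z|^2+C-k$ for every $k$. So $\Psi_v\equiv-\infty$, and the Ohsawa norm is singular at $0$ by Theorem~\ref{main}.
\end{example}

\begin{thebibliography}{HTW23}
\footnotesize

\bibitem[B09]{B09} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) 169 (2009), 531--560.

\bibitem[BL16]{BL16} B. Berndtsson and L. Lempert, \emph{A proof of the Ohsawa--Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan 68 (2016), 1461--1472.

\bibitem[BFJ08]{BFJ08} S. Boucksom, C. Favre and M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. 44 (2008), 449--494.

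\bibitem[C24]{C24} Z. Chen, \emph{Stable degeneration of families of klt singularities with constant local volume}, arXiv:2405.19273.

\bibitem[D92]{D92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[D15]{D15} J.-P. Demailly, \emph{Extension of holomorphic functions defined on non reduced analytic subvarieties}, Adv. Lect. Math. 35.1, Int. Press, 2016, 191--222.

\bibitem[Gu19]{Gu19} Q. Guan, \emph{A sharp effectiveness result of Demailly's strong openness conjecture}, Adv. Math. 348 (2019), 51--80; arXiv:1709.05880.

\bibitem[GZ15a]{GZ15a} Q. Guan and X. Zhou, \emph{A proof of Demailly's strong openness conjecture}, Ann. of Math. (2) 182 (2015), 605--616.

\bibitem[GZ15b]{GZ15b} Q. Guan and X. Zhou, \emph{A solution of an $L^2$ extension problem with an optimal estimate and applications}, Ann. of Math. (2) 181 (2015), 1139--1208.

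\bibitem[HTW23]{HTW23} Y. He, J. Testorf and X. Wang, \emph{Ross--Witt Nystr\"om correspondence and Ohsawa--Takegoshi extension}, arXiv:2311.03840.

\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012), 2145--2209.

\bibitem[JM14]{JM14} M. Jonsson and M. Musta\c{t}\u{a}, \emph{An algebraic approach to the openness conjecture of Demailly and Koll\'ar}, J. Inst. Math. Jussieu 13 (2014), 119--144.

\bibitem[K21]{K21} D. Kim, \emph{$L^2$ extension of holomorphic functions for log canonical pairs}, J. Math. Pures Appl. (9) 177 (2023), 198--213.

\bibitem[KK23]{KK23} D. Kim and J. Koll\'ar, \emph{Log canonical singularities of plurisubharmonic functions}, arXiv:2312.16140.

\bibitem[KW25]{KW25} D. Kim and X. Wang, \emph{$L^2$ extension of holomorphic functions in the general non-analytic setting}, arXiv:2505.00801.

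\bibitem[Ks94]{Ks94} C. Kiselman, \emph{Attenuating the singularities of plurisubharmonic functions}, Ann. Polon. Math. 60 (1994), 173--197.

\bibitem[LX24]{LX24} Y. Liu and C. Xu, \emph{A note on Koll\'ar valuations}, arXiv:2406.00228.

\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu and Z. Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. (2) 196 (2022), 507--566.

\bibitem[O01]{O01} T. Ohsawa, \emph{On the extension of $L^2$ holomorphic functions V}, Nagoya Math. J. 161 (2001), 1--21.

\bibitem[OT87]{OT87} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. 195 (1987), 197--204.

\bibitem[X20]{X20} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. (2) 191 (2020), 1003--1030.

\bibitem[XZ25]{XZ25} C. Xu and Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025); arXiv:2205.10915.

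\bibitem[ZZ22]{ZZ22} X. Zhou and L. Zhu, \emph{Extension of cohomology classes and holomorphic sections defined on subvarieties}, J. Algebraic Geom. 31 (2022), 137--179.

\bibitem[Zh23]{Zh23} Z. Zhuang, \emph{Stability of klt singularities}, arXiv:2307.10525.

\end{thebibliography}

\end{document}
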